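\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\RR}{\mathcal R}

\title{Absence of long-range order in hypercubic Potts ice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Colour the edges of a large even torus of dimension $d\ge3$ with $2d$ colours, uniformly among the colourings in which every colour appears once at each vertex. This zero-temperature Potts antiferromagnet, known as Potts ice, is predicted to be disordered. We prove that it has no long-range colour order: the colours of two edges are asymptotically independent, on average over the second edge.

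The difficulty comes from two-coloured paths that may be infinite. We show that these have density zero and are indistinguishable, both from one another and from their own reversals. The proof combines a finite surgery, which reconnects infinite paths in spite of the hard constraints, with a fourth moment inequality coming from reflection positivity.
\end{abstract}

\tableofcontents

\section{Introduction and results}

Let $T_L=(\Z/L\Z)^d$ be the torus of even side $L\ge4$ and let $q=2d$. Let $\P_L$ be the uniform measure on the maps $\chi:E(T_L)\to\{1,\dots,q\}$ under which each colour appears exactly once at every vertex. In combinatorial terms, $\chi$ is a uniformly random {\bf 1-factorization}. In statistical physics it is the zero-temperature antiferromagnetic Potts model on the line graph, called {\bf Potts ice} in \cite{PPM}. A subsequential weak limit $\mu$ of the measures $\P_L$ will be called a {\bf limit state}. It is invariant under the automorphisms of $\Z^d$ and under permutations of the colours.

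The planar versions of this model are classical. They include Baxter's three-colouring of the hexagonal lattice \cite{Bax} and the four-colouring of the square lattice, both of which have been studied through height functions \cite{HR,KH}. In three dimensions, each colour gives rise to a divergence-free field, and the model is predicted to be in a {\bf Coulomb phase}, with no order and with dipolar correlations. This was proposed for the diamond lattice by Khemani, Moessner, Parameswaran and Sondhi \cite{KMPS}. Potts, Parameswaran and Moessner \cite{PPM} extended the prediction to general $q$ and tested it on the six-colouring of $\Z^3$. The evidence consists of an effective Gaussian field theory and of simulations.

Already the absence of order requires an argument, since entropy alone can make a Potts antiferromagnet order. This {\bf order by disorder} occurs for uniform vertex colourings of $\Z^d$ when $d$ is large compared with the number of colours \cite{GKRS,FP,PS}. Potts ice has a natural candidate for it too. In a {\bf columnar} colouring, the colour of an edge is determined by its direction and by the parity of its position in that direction, so that every plaquette is two-coloured and can be flipped. Correlation decay results for edge colourings, such as \cite{CWZZ}, require many more colours than the degree, whereas in our model no single edge can ever be recoloured. We know of no earlier rigorous result that decides the question in any dimension $d\ge3$. Our main theorem decides it in all of them.

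\begin{theorem}\label{t.order}
Let $d\ge3$. For any edge $e$, as $L\to\infty$ along the even integers,
\begin{equation}\label{e.main}
\frac1{|E(T_L)|}\sum_{f\in E(T_L)}\Big|\P_L\big(\chi(e)=\chi(f)\big)-\frac1q\Big|\longrightarrow0 .
\end{equation}
The same holds in every limit state $\mu$, with $f$ averaged over growing boxes. Moreover, for any finite-index subgroup of translations, in almost every ergodic component of $\mu$ each edge takes each colour with probability $1/q$.
\end{theorem}

In physical language, the colour structure factor has no Bragg peak at any wave vector. In particular, there is no columnar order.

The edges of colours $1$ and $2$ form a $2$-regular subgraph $D$, whose components are the {\bf Kempe chains}, or just {\bf chains}. Exchanging the two colours along a chain preserves $\P_L$, so Theorem~\ref{t.order} would be easy if all chains were short. However, simulations in three dimensions show chains that wind around the torus \cite{KMPS,PPM}. An infinite chain could carry order, by placing one of its colours on some class of edges more often than the other. It would then look different in its two directions. Our second theorem excludes this. Here $\La_n=\{-n,\dots,n\}^d$, and an observable is a local function of $D$ and a directed edge, possibly multiplied by a plane wave (see Subsection~\ref{ss.defs}).

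\begin{theorem}\label{t.chains}
Let $d\ge3$. In every limit state the following hold.
\begin{enumerate}
\item[(i)] We have $\E\sum_\gamma|\gamma\cap E(\La_n)|^2=o(n^{2d})$, where $\gamma$ runs over all chains. The number of infinite chains is almost surely $0$ or $\infty$.
\item[(ii)] For every observable, almost surely, its averages along all the rays of $D$ exist and are equal.
\item[(iii)] The infinite chains are {\bf indistinguishable}: given a translation-invariant Borel property of the pair $(D,\gamma)$, almost surely all infinite chains have it or none does.
\end{enumerate}
\end{theorem}

Indistinguishability was introduced by Lyons and Schramm \cite{LS}. For two-ended clusters we use the {\bf grafting} technique of El Alami, Pete and Tim\'ar \cite{EPT}: the statistics of a path can be read off from either of its ends, so two ends that can be joined by a surgery must have matching statistics. The main work is to produce the surgery. A $2$-regular spanning subgraph can be rigid in a large box, and a modification that makes it regular in the box may also push all infinite chains out. We prevent this by planting four {\bf sources} of flux. A source cannot lie on a finite cycle, so moving the sources into a box brings four infinite chains with them. To move them we need a patching theorem for two disjoint matchings. Our proof adapts the argument by Hall's theorem, flux and isoperimetry that Chandgotia, Sheffield and Wolfram \cite{CSW} gave for a single matching of $\Z^3$.

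The surgery needs at least four infinite chains, so we must also rule out, for example, a single space-filling chain. This is done by {\bf reflection positivity} \cite{FILS}, together with the correspondence between spin flips and loops familiar from quantum spin systems \cite{Toth,AN}. The inequality that we obtain forces a macroscopic cycle of the torus to visit a small window and a large window in the same proportions all along its length. An infinite chain of positive density would violate it.

The rest of the Coulomb phase prediction is not proved here. We obtain no rate of decay, and the decay is on average rather than pointwise. We do not show that infinite chains exist, or that the limit state is unique. Other boundary conditions and the diamond lattice are not covered, as our reflections are unavailable there, and the surgery uses $d\ge3$.

\medskip
Section~\ref{s.general} contains the surgery, which is deterministic. In Section~\ref{s.appl} we check its hypotheses for limit states and prove the two theorems.

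\section{Definitions and general lemmas}\label{s.general}

\subsection{Definitions}\label{ss.defs}

Throughout, $d\ge3$ and $q=2d$. We write $\mathbf e_i$ for the unit vectors and $(x,i)$ for the edge $\{x,x+\mathbf e_i\}$. For $S\subset\Z^d$, let $E(S)$ be the set of edges with both endpoints in $S$, and $\partial S$ the set of those with exactly one. Let $\eps(x)=(-1)^{x_1+\dots+x_d}$, and call $x$ even if $\eps(x)=1$. Subgraphs are identified with their edge sets. The positive constants $c,C$ may change from line to line, and depend only on $d$ unless we say otherwise.

A {\bf 2-factor} is a subgraph $D$ of $\Z^d$ in which every vertex has degree $2$. Its chains are its components, which are cycles or bi-infinite paths. A {\bf ray} is a one-sided infinite path in $D$, and an {\bf end} is a class of rays that eventually coincide. A {\bf finite modification} of $D$ is a 2-factor that differs from $D$ in finitely many edges. It has the same ends as $D$, but may pair them differently.

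An {\bf observable} is a bounded complex function $F(D,u,v)$ of a 2-factor and a directed edge $uv$ of it, which depends on $D$ only within a fixed distance of $u$, and which satisfies
\[
F(D+z,u+z,v+z)=e^{\ii k\cdot z}F(D,u,v)\qquad\text{for some }k\in\R^d\text{ and all }z\in2\Z^d .
\]
Its reversal is $F^*(D,u,v)=F(D,v,u)$. Its average along a ray $(v_j)_{j\ge0}$ is
\[
t_F=\lim_{T\to\infty}\frac1T\sum_{j<T}F(D,v_j,v_{j+1}).
\]
When it exists, this limit depends only on the end, and is unchanged by finite modifications.

Let $t$ be a labelling of the ends of $D$ by elements of a set with an involution $v\mapsto v^*$. We call $t$ {\bf stable} if, in every finite modification of $D$, the two ends of each infinite chain have labels of the form $v$ and $v^*$.

Let $X$ be a set of four even vertices. A {\bf split colouring} of $D$ with {\bf sources} $X$ is a partition $D=A\sqcup B$ with
\[
\deg_A=1+\one_X,\qquad \deg_B=1-\one_X .
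\]
Direct the edges of $A$ from even to odd and those of $B$ from odd to even. Then a source has two outgoing edges, and every other vertex has one incoming and one outgoing edge. As there are no sinks, \emph{the sources lie on four distinct infinite chains}. Conversely, suppose that $D$ is properly coloured with $1$ and $2$, and choose even vertices on four distinct infinite chains. For each of them, exchange the colours on the ray that leaves it along colour $2$. This gives a split colouring, with $A$ the edges of colour $1$.

The {\bf residual graph} $\RR(B)$ consists of the edges of $B$, directed from odd to even, and the edges outside $D$, directed from even to odd. We define $\RR(A)$ in the same way, with $A$ in place of $B$. A directed graph on $\Z^d$ has {\bf infinite cuts} if infinitely many of its edges leave $S$ whenever $S$ and $\Z^d\setminus S$ are both infinite. A split colouring is {\bf flexible} if $\RR(A)$ and $\RR(B)$ have infinite cuts. The following is our main tool.

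\begin{proposition}\label{p.graft}
Let $D$ be a 2-factor with a flexible split colouring, and let $t$ be a stable labelling of its ends. Then the eight ends of the chains through the sources all have the same label.
\end{proposition}

Its proof begins by bringing the sources to a standard position. For $s\in\Z$ and $y\in\{0,1\}^2$, write $(s,y)$ for the vertex $(s,y_1,y_2,0,\dots,0)$. Let $D^\circ$ consist of all edges in direction $\mathbf e_1$, and let $X^\circ$ consist of the four even vertices $(s,y)$ with $s\in\{0,1\}$. Fix a split colouring $(A^\circ,B^\circ)$ of $D^\circ$ with sources $X^\circ$.

\begin{lemma}\label{l.patch}
Any flexible split colouring $(A,B)$ can be changed on finitely many edges into a split colouring $(A',B')$ of a 2-factor $D'$ that has sources $X^\circ$ and agrees with $(A^\circ,B^\circ)$ on $E(\La_2)$.
\end{lemma}

We will check flexibility through two conditions. For an integer $\ell\ge1$, the {\bf blocks} are the cubes $\ell z+\{0,\dots,\ell\}^d$ with $z\in\Z^d$, and two blocks are adjacent if they intersect. A block has a {\bf wall} if all of its edges between some two consecutive layers belong to $D$. The {\bf current} of an edge set $M$ in a cube $Q$ is
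\[
J_i(M,Q)=\sum_{x\in Q}\eps(x)\one\big((x,i)\in M\big).
\]

\begin{lemma}\label{l.flex}
A split colouring $(A,B)$ of $D$ is flexible if both of the following hold.
\begin{enumerate}
\item[(W)] For some $\ell$ and all large $n$, in every connected set of at least $\sqrt n$ blocks that meets $\La_n$, at least half of the blocks have no wall.
\item[(Z)] There is a sequence of integers $K\to\infty$ such that, with $n=K^{d+1}$, for each $i$ and each $M\in\{A,B,E(\Z^d)\setminus D\}$,
\[
\sum_Q|J_i(M,Q)|=o(n^d).
\]
The sum is over the cubes $Q=Kz+\{1,\dots,K\}^d$, $z\in\Z^d$, contained in $\La_{3n}$.
\end{enumerate}
\end{lemma}

\subsection{Proofs of the general lemmas}

\begin{proof}[Proof of Proposition~\ref{p.graft}]
Take $(A',B')$ and $D'$ from Lemma~\ref{l.patch}. We claim that the eight ends attached to the sources carry the same multiset of labels in $D$ and in $D'$.

Each end is outgoing or incoming, in the same way for both split colourings. An end with label $v$ gets the charge $v$ if it is outgoing, and the charge $v^*$ if it is incoming. An infinite chain with no source has one end of each kind, and by stability their charges agree. A chain with a source has two outgoing ends. Take a box that contains both sets of sources and all the changed edges, and let $\mathcal E$ be the finite set of ends of the chains that meet it. This set is the same for $D$ and $D'$, because the chains that avoid the box are the same. For a label $v$, count the outgoing ends of charge $v$ in $\mathcal E$ and subtract the number of incoming ones. For either split colouring, the result is the number of ends labelled $v$ on chains with a source. This proves the claim.

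For $y\in\{0,1\}^2$, the segment $\{(s,y):|s|\le2\}$ lies in $D'$ and contains a source. Hence the four segments lie on four distinct infinite chains $\gamma_y$. Let $v_y$ be the label of the end of $\gamma_y$ reached by leaving the segment to the right. The left end then has label $v_y^*$.

Let $y$ and $y'$ be neighbours. Remove the edges $\{(0,y),(1,y)\}$ and $\{(0,y'),(1,y')\}$, and add the other two sides of their plaquette. This joins the right ends of $\gamma_y$ and $\gamma_{y'}$, so $v_{y'}=v_y^*$ by stability. Thus, for some $v$,
\[
v_{00}=v_{11}=v,\qquad v_{01}=v_{10}=v^*.
\]
Now make a different modification of $D'$. Remove $\{(0,y),(1,y)\}$ for $y\in\{00,10\}$, remove $\{(-1,y),(0,y)\}$ for $y\in\{01,11\}$, and add
\[
\{(1,00),(1,10)\},\quad\{(-1,01),(-1,11)\},\quad\{(0,00),(0,01)\},\quad\{(0,10),(0,11)\}.
\]
The result is a 2-factor in which the left end of $\gamma_{00}$ is joined to the right end of $\gamma_{01}$. Both have label $v^*$, so stability gives $v=v^*$. Hence all eight labels equal $v$.
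\end{proof}

For Lemma~\ref{l.patch} we need a consequence of the max-flow min-cut theorem. Let $\Gamma$ be a subgraph of $\Z^d$, with all vertices retained, and let $M\subset\Gamma$. The residual graph of $M$ in $\Gamma$ directs the edges of $M$ from odd to even and the other edges of $\Gamma$ from even to odd. An {\bf $h$-factor} is a subgraph with degree function $h$.

\begin{lemma}\label{l.flow}
Suppose that $\delta=\eps\cdot(h-\deg_M)$ has finite support and sum zero, that the residual graph of $M$ in $\Gamma$ has infinite cuts, and that $\Gamma$ has an $h$-factor. Then $\Gamma$ has an $h$-factor that differs from $M$ in finitely many edges.
\end{lemma}

\begin{proof}
For $N\subset\Gamma$, the set $M\triangle N$ is an $h$-factor exactly when, in the residual directions, the out-degree of $N$ minus its in-degree is $\delta$. Gale's theorem \cite{Gale} states that in a finite directed graph, with $\delta$ integer-valued and of sum zero, such a set $N$ exists if and only if $\delta(S)\le\mathrm{out}(S)$ for every vertex set $S$. Here $\delta(S)=\sum_{x\in S}\delta(x)$, and $\mathrm{out}(S)$ is the number of edges leaving $S$.

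If no finite $N$ exists, then for every large $n$ some $S_n\subset\La_n$ violates this condition inside $\La_n$. A subsequential pointwise limit $S$ satisfies $\mathrm{out}(S)<\delta(S)$ in the whole residual graph. Since cuts are infinite, $S$ or its complement is finite. By assumption there is a possibly infinite $N$ with the required degrees. Summing them over whichever of $S$ and its complement is finite gives $\delta(S)\le\mathrm{out}(S)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.patch}]
Let $m$ be the number of edges with an endpoint in $\La_2$, and let $\rho=2m+11$. We apply Lemma~\ref{l.flow} twice. Both times $\delta$ has sum zero, because $X$ and $X^\circ$ each consist of four even vertices and a single edge contributes zero to $\sum_x\eps(x)\deg(x)$.

First take $\Gamma=E(\Z^d)\setminus E(\La_\rho)$ and $M=A\cap\Gamma$, and let $h$ be the degree function of $A^\circ\cap\Gamma$. The residual graph contains all but finitely many edges of $\RR(A)$. We obtain a set $A'$ of degrees $1+\one_{X^\circ}$ that agrees with $A^\circ$ on $E(\La_\rho)$ and differs from $A$ in finitely many edges. It may intersect $B$.

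Next take $\Gamma=E(\Z^d)\setminus(A'\cup E(\La_2))$ and $M=B\cap\Gamma$, and let $h$ be the degree function of $B^\circ\setminus E(\La_2)$. The residual graph contains all but finitely many edges of $\RR(B)$. If $\Gamma$ has an $h$-factor, then Lemma~\ref{l.flow} gives one that differs finitely from $B$, and adding $B^\circ\cap E(\La_2)$ to it gives the required $B'$.

It remains to find an $h$-factor. Since $h\le1$, this is a perfect matching of the graph induced by $\Gamma$ on $U=\{h=1\}$, a set that contains $\Z^d\setminus\La_2$. By Hall's theorem for locally finite graphs \cite{Hall}, it is enough to show that $|N(Y)|\ge|Y|$ for every finite $Y\subset U$ of one parity, where $N(Y)$ is the neighbourhood in this graph. Let $Y$ be a minimal counterexample. Then $S=Y\cup N(Y)$ is connected.

If $S\subset\La_{\rho-1}$, then $B^\circ\setminus E(\La_2)$ matches $Y$ into $N(Y)$, because $A'=A^\circ$ on $E(\La_\rho)$. So $S\not\subset\La_{\rho-1}$. Let $G'=E(\Z^d)\setminus A'$, which has degree $q-1$ outside $X^\circ$ and degree $q-2$ on $X^\circ$. If $S\cap\La_3=\emptyset$, then all $G'$-edges at $Y$ lead to $N(Y)$, which gives $(q-1)|Y|\le(q-1)|N(Y)|$. So $S$ meets $\La_3$.

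There are at least $(q-1)|Y|-4$ edges of $G'$ at $Y$, and all but at most $m$ of them lead to $N(Y)$. There are at most $(q-1)|Y|$ edges of $G'$ at $N(Y)$. Hence $|\partial S\cap G'|\le2m+4$. On the other hand, the connected set $S$ meets at least $\rho-2$ parallel coordinate hyperplanes. In each of them, a vertex of $S$ with the largest coordinate sum has $d-1\ge2$ edges of $\partial S$. At most one of these is in $A'$, unless the vertex is a source. Thus $|\partial S\cap G'|\ge\rho-6>2m+4$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.flex}]
We treat $\RR=\RR(B)$. The proof for $\RR(A)$ is the same with $A$ and $B$ exchanged. Send a flow of $q-2$ along each edge of $\RR$ in $B$, and a flow of $1$ along each of its other edges. This flow is conserved at all vertices outside $X$. The net flow from $x$ to $x+\mathbf e_i$ is
\[
\varphi_i(x)=\eps(x)\Big(\one\big((x,i)\notin D\big)-(q-2)\one\big((x,i)\in B\big)\Big).
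\]
Suppose that $S$ and its complement are infinite, but only finitely many edges of $\RR$ leave $S$. We will show that a macroscopic flux must escape to infinity through $S$, in contradiction with (Z). In this proof, constants may depend on $\ell$ and $S$.

\emph{Step 1: we may assume that $S$ and its complement are connected.} Let $V$ be a finite nonempty set with no source. A vertex of $V$ with the largest coordinate sum has at least $d$ edges in $\partial V$, so $\partial V\not\subset A$. By conservation, some edge of $\RR$ leaves $V$ and some edge enters it. It follows that $S$ has only finitely many finite components, and hence an infinite component $S_1$. For the same reason, $\Z^d\setminus S_1$ has an infinite component $S_2$. Replace $S$ by the connected set $\Z^d\setminus S_2$. Every edge leaving it goes from $S_1$ to $S_2$, so it also left the original set.

Now $\partial S$ is an infinite minimal cutset. By \cite[Lemma 1]{Tim}, any two edges of such a cutset are linked by a sequence of its edges in which consecutive ones share a plaquette. Call a block {\bf cut} if it contains an edge of $\partial S$. The cut blocks thus form an infinite connected set.

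\emph{Step 2: a positive fraction of $\partial S$ lies outside $A$.} Put
\[
\alpha(n)=|\partial S\cap E(\La_n)|,\qquad\alpha'(n)=|(\partial S\setminus A)\cap E(\La_n)|.
\]
Consider a cut block with no source, all of whose edges from $\partial S$ are in $A$, and let $e$ be one of these edges. A plaquette of the block through $e$ has an even number of sides in $\partial S$. The two sides adjacent to $e$ are not in $A$, so the opposite side is in $\partial S$, and hence in $A$. Repeating this, we find that the block has a wall. So a cut block with no source and no wall contains an edge of $\partial S\setminus A$.

Consider the set of cut blocks contained in $\La_{2n}$. By Step 1, each of its components that meets $\La_n$ has at least $n/\ell-3$ blocks, so (W) applies to it for large $n$. Therefore $\alpha(n)\le C\alpha'(2n)+C$. Since $\alpha(n)\to\infty$, we get $\alpha'(n)\to\infty$ and, for large $n$,
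\begin{equation}\label{e.alpha}
\alpha(n)\le C\alpha'(2n).
\end{equation}

\emph{Step 3: the flux is large.} Let $\Phi(m)$ be the net flow from $S\cap\La_m$ to $\Z^d\setminus\La_m$, and let $\Phi_n=\sum_{m=n}^{2n-1}\Phi(m)$. All but finitely many edges of $\partial S\setminus A$ carry a flow of at least $1$ into $S$. Conservation in $S\cap\La_m$ therefore gives $\alpha'(m)\le\Phi(m)+C$. So, for large $n$,
\begin{equation}\label{e.flux}
n\alpha'(n)\le2\Phi_n .
\end{equation}
Clearly $\Phi_n\le C|S\cap\La_{2n}|$. The total flow out of $\La_m$ is bounded, so also $\Phi_n\le C|\La_{2n}\setminus S|+Cn$. By the edge-isoperimetric inequality in a box \cite{BL}, the smaller of these two sets has at most $C\alpha(2n)^{d/(d-1)}$ vertices. With \eqref{e.alpha} and \eqref{e.flux}, we obtain for large $n$
\[
\alpha(n)\le Cn^{d-1}\qquad\text{and}\qquad n\alpha(n)\le C\alpha(4n)^{d/(d-1)} .
\]
For $g(n)=\alpha(n)/n^{d-1}$, the second inequality reads $g(4n)\ge c\,g(n)^{(d-1)/d}$. Iterating this from a positive value shows that $g$ is bounded below along a geometric sequence. As $\alpha$ is increasing, $\alpha(n)\ge cn^{d-1}$ for all large $n$. By \eqref{e.alpha} and \eqref{e.flux}, we conclude that $\Phi_n\ge cn^d$.

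\emph{Step 4: the flux is small.} Take $K$ and $n$ from (Z). The quantity $\Phi_n$ is the sum, over $x\in S$ with $n\le\|x\|_\infty<2n$, of the flow from $x$ to its neighbours of larger norm. Among the cubes $Q$ that meet this annulus, discard those that meet both $S$ and its complement. Also discard those that are not contained in one of the $2d$ regions
\[
\{x:\ n\le\pm x_i<2n,\ \ |x_j|<|x_i|\text{ for all }j\ne i\}.
\]
Since $\alpha(3n)\le Cn^{d-1}$, only $O(n^{d-1})$ cubes are discarded, and they contribute $O(K^dn^{d-1})=o(n^d)$. A remaining cube contributes $0$ if it is disjoint from $S$. Otherwise it contributes $\pm\sum_{x\in Q}\varphi_i(x)+O(K^{d-1})$ for some $i$. By (Z), the total is $o(n^d)+O(n^d/K)=o(n^d)$, which contradicts Step 3.
\end{proof}

\section{Application to Potts ice}\label{s.appl}

Fix a limit state $\mu$. Let $M_a$ be the set of edges of colour $a$, and let $D=M_1\cup M_2$. We direct $M_1$ from even to odd and $M_2$ from odd to even. Colouring a chain properly with $1$ and $2$ is then the same as orienting it. We write $\E_L$ and $\E$ for expectations under $\P_L$ and $\mu$.

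\subsection{Local changes and walls}

A local change of $D$ need not extend to a local change of $\chi$. Nevertheless, the law of $D$ tolerates every such change.

\begin{lemma}\label{l.energy}
Let $E_0$ be a finite set of edges, and let $\zeta,\zeta'\subset E_0$ have the same degree at every vertex. For every Borel set $\mathcal A$,
\[
\mu\big(D\cap E_0=\zeta',\ D\setminus E_0\in\mathcal A\big)\ge(2q^2)^{-|\zeta\setminus\zeta'|}\,\mu\big(D\cap E_0=\zeta,\ D\setminus E_0\in\mathcal A\big).
\]
In particular, a property that holds almost surely for $D$ holds almost surely for all finite modifications of $D$.
\end{lemma}

\begin{proof}
On the torus, the number of colourings with a given $D$ is $2^{\mathrm{cyc}(D)}Z(E(T_L)\setminus D)$. Here $\mathrm{cyc}$ counts cycles, and $Z(H)$ counts the proper edge colourings of $H$ with $q-2$ colours. Replacing $k$ edges of $D$ lowers $\mathrm{cyc}(D)$ by at most $k$. Deleting an edge from $H$ divides $Z(H)$ by at most $q$.

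Adding an edge $uv$ to $H$ also divides $Z(H)$ by at most $q$, provided that all degrees remain at most $q-2$. This follows from K\H onig's recolouring argument \cite{Kon}. Given a colouring of $H$, choose a colour $a$ missing at $u$ and a colour $b$ missing at $v$. If $a\neq b$, exchange them on the $(a,b)$-path that starts at $v$. This path could only reach $u$ along colour $b$, after an even number of steps, which parity forbids. We may thus give $uv$ the colour $a$. The original colouring is determined by the new one and by $b$.

Making $k=|\zeta\setminus\zeta'|$ deletions and then $k$ additions proves the inequality for $\P_L$. It passes to $\mu$ for cylinder sets, and then to Borel sets. The last statement follows because there are countably many triples $(E_0,\zeta,\zeta')$.
\end{proof}

\begin{lemma}\label{l.walls}
Condition (W) holds almost surely.
\end{lemma}

\begin{proof}
Call a box of $2\times3\times\dots\times3$ vertices a cell, and say that it is full if the $3^{d-1}$ edges between its two layers are in $D$. Let $uv$ be the central edge of a full cell. Each of the $2(d-1)\ge4$ plaquettes through $uv$ has its opposite side in $D$. Each of $u$ and $v$ has only one further edge in $D$, so one of these plaquettes has exactly two sides in $D$. Flipping it gives a configuration in which the cell is not full, and this map is at most $2(d-1)$-to-one. By Lemma~\ref{l.energy}, given $D$ outside the cell, the cell is full with probability at most $1-c$.

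A wall has $d\ell$ possible positions in a block, and each position requires $\lfloor\ell/3\rfloor$ disjoint cells to be full. Any $N$ blocks include $2^{-d}N$ disjoint ones. Hence, for large $\ell$, they all have walls with probability at most $p^N$, where
\[
p=\big(d\ell(1-c)^{\lfloor\ell/3\rfloor}\big)^{2^{-d}}\longrightarrow0\qquad\text{as }\ell\to\infty .
\]
There are at most $Cn^dC^N$ connected sets of $N$ blocks that meet $\La_n$. So (W) fails at $n$ with probability at most $Cn^d\sum_{N\ge\sqrt n}(2C\sqrt p)^N$. For large $\ell$ this is summable in $n$, and the Borel--Cantelli lemma applies.
\end{proof}

\subsection{Currents and densities}

The reflection $\vartheta:x_1\mapsto1-x_1$ exchanges the halves $\{-L/2<x_1\le0\}$ and $\{0<x_1\le L/2\}$ of the torus. Let $\mathcal C$ be the set of edges between the halves; each of them is fixed by $\vartheta$. For a colouring $\xi$ of $\mathcal C$, let $\Psi(\xi)$ be the number of ways to colour the edges inside one half so that the result is proper at every vertex of that half. This number is the same for both halves, so $T_L$ has $\|\Psi\|^2=\sum_\xi\Psi(\xi)^2$ proper colourings. Given $\xi$, the two halves are independent and have mirror-image laws. Therefore
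\begin{equation}\label{e.rp}
\E_L\big[G\cdot(G\circ\vartheta)\big]\ge0
\end{equation}
for every real function $G$ of the colours in one half. This passes to $\mu$ for local $G$, and holds in every coordinate direction.

\begin{lemma}\label{l.current}
For every colour $a$ and direction $i$, we have $\E J_i(M_a,Q)^2=o(|Q|^2)$ as the side of the cube $Q$ tends to infinity.
\end{lemma}

\begin{proof}
Translation by $z$, multiplied by $\eps(z)$, defines a unitary action of $\Z^d$ on $L^2(\mu)$. By the mean ergodic theorem for this action, $J_i(M_a,Q)/|Q|$ converges in $L^2$ to a real random variable $J$, uniformly in the position of $Q$. Let $\vartheta$ be the reflection in a direction $j\ne i$, and take $Q\subset\{x_j\le0\}$. As $\vartheta$ changes parity, $J_i(M_a,Q)\circ\vartheta=-J_i(M_a,\vartheta Q)$. Now \eqref{e.rp} gives $-\E J^2\ge0$ in the limit, so $J=0$.
\end{proof}

\begin{lemma}\label{l.density}
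We have $\E\sum_\gamma|\gamma\cap E(\La_n)|^2=o(n^{2d})$.
\end{lemma}

\begin{proof}
Define the window $W(r)=\{(x,1):x\in\La_r,\ x_1=0\}$, and let
\[
p(r)=|W(r)|^{-2}\sum_{e,f\in W(r)}\mu(e\text{ and }f\text{ lie on the same chain}).
\]
The set $E(\La_n)$ is the union of $2dn$ congruent copies of $W(n)$. By Cauchy--Schwarz, it is enough to show that $p(r)\to0$. We work on a large torus, with $W_1=W(r)$ and $W_2=W(R)$ for some $R>r$. Both windows are subsets of $\mathcal C$.

\emph{Step 1: four defects.} For a matrix $O$ indexed by the colourings of $\mathcal C$, put $\langle O\rangle=\langle\Psi,O\Psi\rangle/\|\Psi\|^2$. Its row index is the colouring seen from the left half, and its column index the one seen from the right half. For $e\in W_2$, one of the colours $1,2$ directs $e$ to the left and the other directs it to the right. Let $s_e$ act on the coordinate $e$ only, by the $q\times q$ matrix with a single entry $1$, in the row of the first of these colours and the column of the second. Thus $s_e$ places a source at the midpoint of $e$, and its transpose $s_e^*$ places a sink there.

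Fix $D$ and the colours of the other edges. A cycle of $D$ with no defect has two orientations. A cycle with defects has one orientation if its sources and sinks alternate, and none otherwise. So, for distinct edges,
\[
\langle s_{e_1}s_{e_2}^*s_{e_3}s_{e_4}^*\rangle=\E_L\,\kappa ,
\]
where $\kappa$ is defined as follows. It is $1/2$ if the four edges lie on one cycle, with $\{e_1,e_3\}$ and $\{e_2,e_4\}$ alternating. It is $1/4$ if they lie on two cycles, each containing one of $e_1,e_3$ and one of $e_2,e_4$. In all other cases it is $0$.

Let $O_j=|W_j|^{-1}\sum_{e\in W_j}s_e$ and $N_j=O_jO_j^*$. These $N_j$ are symmetric, so
\begin{equation}\label{e.pos}
\langle N_1^2\rangle+\langle N_2^2\rangle-2\langle N_1N_2\rangle=\big\langle(N_1-N_2)^2\big\rangle\ge0 .
\end{equation}

\emph{Step 2: crossing chords.} View each cycle $\gamma$ of $D$ as a circle. Let $\lambda_{j,\gamma}$ be the measure that spreads mass $1/|W_j|$ uniformly over each edge of $\gamma\cap W_j$. Write $a_\gamma$ and $b_\gamma$ for the total masses of $\lambda_{1,\gamma}$ and $\lambda_{2,\gamma}$. The vectors $a$ and $b$ have $\ell^1$-norm at most $1$, and $\|\cdot\|$ denotes the $\ell^2$-norm. When $a_\gamma b_\gamma>0$, sample two independent points from each of the two normalized measures. Let $\omega_\gamma$ be the probability that the chord joining the first pair crosses the chord joining the second pair.

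If the chords $e_1e_2$ and $e_3e_4$ cross, then sources and sinks do not alternate. If they do not cross, then alternation holds for exactly one of the two orders of $e_1,e_2$. Adding the terms with two cycles, we get
\begin{align*}
4\langle N_1N_2\rangle
&=\E_L\Big[\sum_\gamma a_\gamma^2b_\gamma^2(1-\omega_\gamma)+\sum_{\gamma\ne\gamma'}\big(a_\gamma^2b_{\gamma'}^2+a_\gamma b_\gamma a_{\gamma'}b_{\gamma'}\big)\Big]+O(|W_1|^{-1})\\
&=\E_L\Big[\|a\|^2\|b\|^2+(a\cdot b)^2-\sum_\gamma a_\gamma^2b_\gamma^2(1+\omega_\gamma)\Big]+O(|W_1|^{-1}).
\end{align*}
The error accounts for coinciding edges. The same formula gives $\langle N_1^2\rangle$ and $\langle N_2^2\rangle$, with crossing probability $1/3$, since the four points are then exchangeable. Put $\Delta=\sum_\gamma a_\gamma^2b_\gamma^2(\frac13-\omega_\gamma)$. Then \eqref{e.pos} becomes
\[
\E_L\Delta\le\E_L\Big[\|a\|^4+\|b\|^4-\|a\|^2\|b\|^2-(a\cdot b)^2-\frac23\sum_\gamma(a_\gamma^2-b_\gamma^2)^2\Big]+O(|W_1|^{-1}).
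\]
We drop the negative sum. What remains in the bracket is Lipschitz on the unit ball and vanishes when $a=b$, so
\begin{equation}\label{e.Delta}
\E_L\Delta\le C\,\E_L\|a-b\|+C|W_1|^{-1}.
\end{equation}

\emph{Step 3: $\Delta$ controls short connections.} Map $\gamma$ to $\R/\Z$ by the normalized $\lambda_{2,\gamma}$-mass from a base point. Let $U,U'$ be the images of the two points sampled from $\lambda_{1,\gamma}$. Given these, the chords cross with probability $2u(1-u)$, where $u\in[0,1)$ represents $U-U'$. From the Fourier series $2u(1-u)=\frac13-\frac2{\pi^2}\sum_{k\ge1}k^{-2}\cos(2\pi ku)$, we obtain
\[
\frac13-\omega_\gamma=\frac2{\pi^2}\sum_{k\ge1}\frac{|\mathbf E\,e^{2\pi\ii kU}|^2}{k^2}\ge0,
\]
where $\mathbf E$ and $\mathbf P$ refer to the sampling of the points. The Fej\'er kernel $\sum_{|k|<m}(1-|k|/m)e^{2\pi\ii ku}$ is nonnegative, and is at least $4m/\pi^2$ for $|u|\le1/(2m)$. Evaluating it at $U-U'$ gives, for every integer $m\ge1$,
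\begin{equation}\label{e.fejer}
\mathbf P\Big(\mathrm{dist}(U,U')\le\frac1{2m}\Big)\le\frac Cm+Cm\Big(\frac13-\omega_\gamma\Big).
\end{equation}

Fix $\rho>r$. Let $\pi_\gamma\le a_\gamma^2$ be the fraction of pairs in $W_1^2$ that lie on a common subpath of $\gamma$ inside $\La_\rho$. Such a subpath has $\lambda_{2,\gamma}$-mass at most $\tau=|E(\La_\rho)|/|W_2|$. If $b_\gamma\ge2m\tau$, then \eqref{e.fejer} bounds $\pi_\gamma/a_\gamma^2$. Using $\pi_\gamma\le a_\gamma^2$ for the other cycles, we find
\[
\sum_\gamma\pi_\gamma b_\gamma^2\le\frac Cm+Cm\Delta+(2m\tau)^2 .
\]
For $0<\delta<1$, treating the cycles with $a_\gamma\le\delta$ separately gives
\[
\sum_\gamma\pi_\gamma\le\delta+\delta^{-2}\sum_\gamma\pi_\gamma a_\gamma^2\le\delta+\delta^{-2}\Big(\sum_\gamma\pi_\gamma b_\gamma^2+2\|a-b\|\Big).
\]
Together with \eqref{e.Delta}, this yields
\begin{equation}\label{e.pi}
\E_L\sum_\gamma\pi_\gamma\le\delta+C\delta^{-2}\Big(\frac1m+m\,\E_L\|a-b\|+\frac m{|W_1|}+m^2\tau^2\Big).
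\end{equation}

\emph{Step 4: taking limits.} Identify the edges $(x,1)$ having $x_1=0$ with the points of $\Z^{d-1}$. Pass to a subsequence along which $\P_L\to\mu$ and, for all such $e$ and $f$, the probability that they lie on the same cycle of the torus converges. The limit is a positive definite function of $e-f$, so it is the Fourier transform of a finite measure $\nu$. Let $\widehat w_r$ be the Fourier transform of the uniform distribution on $W(r)$. Then
\[
\lim_L\E_L\|a-b\|^2=\int|\widehat w_r-\widehat w_R|^2\,d\nu .
\]
This tends to $0$ as $r,R\to\infty$, because $\widehat w_r\to\one_{\{0\}}$ boundedly. In \eqref{e.pi}, let $L\to\infty$, then $R\to\infty$, so that $\tau\to0$, and then $\rho\to\infty$. The left side tends to $p(r)$. We conclude that $\limsup_rp(r)\le\delta+C\delta^{-2}/m$. It remains to let $m\to\infty$ and then $\delta\to0$.
\end{proof}

\subsection{Indistinguishability of the chains}

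\begin{proof}[Proof of Theorem~\ref{t.chains}]
The estimate in (i) is Lemma~\ref{l.density}. It shows that $n^{-d}\max_\gamma|\gamma\cap E(\La_n)|\to0$ in $L^2$. By the ergodic theorem, the union of the infinite chains almost surely has positive density whenever it is nonempty. So their number is $0$ or $\infty$.

For (ii), fix an observable $F$, and first suppose that its wave vector is $k=0$. Consider pairs consisting of $D$ and a directed edge of $D$, modulo $2\Z^d$. They carry a finite measure, obtained from $\mu$ and counting measure on the $2\Z^d$-orbits of directed edges. Moving the edge one step along its chain is an equivariant bijection of the directed edges of $D$, so it preserves this measure. By Birkhoff's theorem, the forward and backward averages of $F$ along a chain exist and agree almost surely. For general $k$, add an independent uniform phase $\theta$, on which translation by $z$ acts as $\theta\mapsto\theta-k\cdot z$. The same argument applies to the invariant function $e^{\ii\theta}F$, and the constant factor $e^{\ii\theta}$ can then be removed. Thus, almost surely, for every infinite chain,
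\begin{equation}\label{e.ends}
t_F(\text{one end})=t_{F^*}(\text{the other end}).
\end{equation}
By Lemma~\ref{l.energy}, almost surely \eqref{e.ends} also holds in every finite modification of $D$. Hence $t=(t_F,t_{F^*})$ is a stable labelling, for the involution that swaps the two coordinates.

Let $K\to\infty$ and $n=K^{d+1}$. By Lemmas~\ref{l.current} and~\ref{l.density}, the quantities
\[
n^{-d}\sum_{Q\subset\La_{3n}}|J_i(M_a,Q)|\qquad\text{and}\qquad n^{-d}\max_\gamma|\gamma\cap E(\La_{4n})|
\]
tend to $0$ in $L^1$, for all $a$ and $i$, where the cubes $Q$ are as in (Z). They tend to $0$ almost surely along a subsequence. Now take any four distinct infinite chains, and form a split colouring $(A,B)$ with one source on each, as in Subsection~\ref{ss.defs}. It differs from $(M_1,M_2)$ only on these four chains, and the complement of $D$ is $M_3\cup\dots\cup M_q$. So (Z) holds, simultaneously for all such choices. Condition (W) holds by Lemma~\ref{l.walls}, and Lemma~\ref{l.flex} shows that $(A,B)$ is flexible. By Proposition~\ref{p.graft}, $t_F$ takes the same value at all eight ends. By (i), any two ends belong to some set of four infinite chains. This proves (ii).

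For (iii), the indicator $I$ of the property is a function on the above measure space that is invariant under the step along the chain. Approximate it in $L^1$ by observables $F_m$ with $k=0$. Birkhoff averages are conditional expectations, so $t_{F_m}\to I$ in $L^1$ on the infinite chains, and almost surely along a subsequence. By (ii), each $t_{F_m}$ takes a single value on all infinite chains, and hence so does $I$.
\end{proof}

\subsection{Absence of long-range order}

\begin{proof}[Proof of Theorem~\ref{t.order}]
Let $\sigma(e)=\one(\chi(e)=1)-\one(\chi(e)=2)$. By colour symmetry,
\begin{equation}\label{e.sigma}
\E\,\sigma(e)\sigma(f)=\frac2{q-1}\Big(\mu\big(\chi(e)=\chi(f)\big)-\frac1q\Big),
\end{equation}
and likewise under $\P_L$. We first show that, for every direction $i$ and every $k\in\R^d$,
\begin{equation}\label{e.bragg}
\frac1{|\La_n|}\sum_{x\in\La_n}e^{\ii k\cdot x}\sigma(x,i)\longrightarrow0\qquad\text{in }L^2(\mu).
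\end{equation}
Let $w(x,i)=e^{\ii k\cdot x}$, and let $w=0$ on edges in the other directions. Put $g=w\sigma$ and $E_n=\{(x,j):x\in\La_n,\ 1\le j\le d\}$. The sum in \eqref{e.bragg} is $\sum_{e\in E_n\cap D}g(e)$, and we split it between finite and infinite chains.

Exchanging the colours on a finite chain preserves $\mu$. So the contributions of distinct finite chains are orthogonal, and by Lemma~\ref{l.density} their sum has second moment $o(n^{2d})$.

For the infinite chains, use the observable $F(D,u,v)=\eps(u)w(uv)$. It satisfies $F^*=-F$, so by \eqref{e.ends} its averages at the two ends of a chain are opposite. By Theorem~\ref{t.chains}(ii) they are also equal. Hence $t_F=0$ at every end. If the colouring directs an edge $e\in D$ from $u$ to $v$, then $g(e)=F(D,u,v)$. For $e$ on an infinite chain, let $g_T(e)$ be the average of $g$ over $T$ consecutive edges of this directed chain, starting with $e$. Let $g_T(e)=0$ for all other edges. Then $g_T(e)\to0$ almost surely and boundedly as $T\to\infty$. The law of $|g_T(e)|$ depends only on $e$ modulo $2\Z^d$, so $\sup_e\|g_T(e)\|_2\to0$. Replacing $g$ by $g_T$ changes the contribution of the infinite chains by $O(Tn^{d-1})$. Letting $n\to\infty$ and then $T\to\infty$ proves \eqref{e.bragg}.

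By \eqref{e.bragg}, the spectral measure of each stationary field $\sigma(\cdot,i)$ has no atoms. By Cauchy--Schwarz, the cross-spectral measures have none either. Wiener's lemma gives
\begin{equation}\label{e.wiener}
\frac1{|\La_n|}\sum_{x\in\La_n}\big|\E\,\sigma(0,i)\sigma(x,j)\big|^2\longrightarrow0\qquad\text{for all }i,j .
\end{equation}
With \eqref{e.sigma}, this is the decay of correlations in $\mu$. Next, the conditional expectation of $\sigma(e)$ on the invariant $\sigma$-field of a finite-index subgroup is a finite sum of projections onto eigenspaces of the translations. It vanishes by \eqref{e.bragg}. This holds for every pair of colours, so each colour has conditional probability $1/q$.

Finally, it is enough to prove \eqref{e.main} along any subsequence for which $\P_L$ converges to some $\mu$. For $k\in(2\pi/L)T_L$, let
\[
S_L(k,i)=L^{-d}\sum_{x\in T_L}e^{\ii k\cdot x}\sigma(x,i),\qquad\eta_L=\max_{k,i}\E_L|S_L(k,i)|^2 .
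\]
Tile the torus by translates of $\La_n$, leaving out $O(nL^{d-1})$ vertices. The triangle inequality gives
\[
\sqrt{\eta_L}\le\max_i\Big(|\La_n|^{-2}\sum_{x,y\in\La_n}\big|\E_L\,\sigma(x,i)\sigma(y,i)\big|\Big)^{1/2}+O(n/L).
\]
Let $L\to\infty$ and then $n\to\infty$. By \eqref{e.wiener}, $\eta_L\to0$. Parseval's identity and Cauchy--Schwarz now give
\[
L^{-d}\sum_{x\in T_L}\big|\E_L\,\sigma(0,i)\sigma(x,j)\big|^2=\sum_k\Big|\E_L\,\overline{S_L(k,i)}\,S_L(k,j)\Big|^2\le\eta_L\sum_k\E_L|S_L(k,i)|^2\le\eta_L .
\]
Together with \eqref{e.sigma}, this proves \eqref{e.main}.
\end{proof}

\end{document}
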